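\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{asptn}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathfrak F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

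\begin{document}
\title{Ginzburg--Landau Theory in Domains with Boundary\\ from BCS Theory at Fixed Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the BCS functional on a domain $L\Omega\subset\R^d$, $d\le3$, with
Dirichlet walls, at a temperature within $O(L^{-2})$ of the bulk critical
temperature. The interaction is a fixed attraction of finite range that is a
convolution square. We prove that, as $L\to\infty$, the minimizer is described by a
solution of the Ginzburg--Landau equation, and we identify its boundary condition.
Apart from a borderline resonant case, it is not the Neumann condition. If the wall
supports boundary superconductivity, the order parameter is the unique positive
solution that diverges at $\partial\Omega$. Otherwise it is the Ginzburg--Landau
minimizer that vanishes at $\partial\Omega$. The proof eliminates the one-particle
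density matrices by a Legendre--Fenchel transform, following an idea of Lemm and
Roos. The resulting functional can be localized in space, is coercive at all relevant
amplitudes, and obeys a maximum principle for operator-valued fields.
\end{abstract}

\section{Introduction}

Close to the critical temperature, BCS theory reduces to Ginzburg--Landau (GL)
theory. Frank, Hainzl, Seiringer and Solovej \cite{FHSS} proved this for periodic
systems. In their limit the interaction and the chemical potential are fixed, the
macroscopic length $L$ tends to infinity, and $T-T_c=O(L^{-2})$. Later work covers
nonzero magnetic flux \cite{DHM} and critical points \cite{FHO}; see \cite{HS} for a
review. A real sample has a boundary, and there the GL equation needs a boundary
condition. The derivation for such samples is recorded as open in \cite{HRS,LR}. The
closest available theorem \cite{FLS} concerns a different regime, zero temperature
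and low density, and yields a Gross--Pitaevskii functional with Dirichlet conditions.

The textbook answer for an insulating wall is the Neumann condition of de Gennes
\cite{dG}. It was called into question by Samoilenka and Babaev \cite{SB1,SB2}, who
found that a wall can raise the critical temperature. This effect was proved at the
linear level in \cite{HRS,RS}. In the phenomenological Landau theory of surfaces
\cite{LuR}, a surface that orders before the bulk gives the \emph{extraordinary}
transition, with a profile proportional to the inverse distance from the surface. A
surface that suppresses order gives the \emph{ordinary} transition, with a Dirichlet
condition. Theorem~\ref{thm:main} derives both alternatives from the nonlinear BCS
functional.

Boundary superconductivity puts the problem outside the reach of the method of
\cite{FHSS}, which expands the total free energy about the normal state. Near the
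wall the pairing is then of order one, so no such expansion holds. Moreover, the
boundary layer has volume of order $L^{d-1}$, while the GL energy is of order
$L^{d-4}$. One needs local estimates that do not presuppose small pairing.

Our starting point is the method of Lemm and Roos \cite{LR}. They minimize first over
the one-particle density matrices, solve this inner problem by Legendre--Fenchel
duality, and deduce coercivity beyond small amplitudes. Their model is
translation-invariant and their transform acts at each momentum separately. Here the
transform is a sum of logarithms of Fredholm determinants. It removes the constraint
$0\le\Gamma\le1$, so that the remaining variable can be cut off in space.

\subsection*{The result and its consequences}

The boundary condition is decided by the Hessian of the normal state on a half-space
at the bulk critical temperature.
\begin{itemize}
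\item If this Hessian has negative spectrum, the GL order parameter diverges like
$\dist(x,\partial\Omega)^{-1}$, with a coefficient determined by the bulk. It is
positive in the whole sample, also slightly above $T_c$. By \cite{RS}, this is the
case at every sufficiently weak coupling in $d=2$, and under further conditions in
$d=1,3$.
\item If this Hessian is nonnegative and has no resonance, the order parameter
satisfies the Dirichlet condition, and the BCS free energy is given by the GL energy.
We show that this case occurs at low density.
\end{itemize}
We do not treat the resonant case between the two, and we do not include external
fields. The coupling is fixed before $L\to\infty$; nothing is claimed about joint
limits.

\section{Setup and main results}\label{sec:setup}

\subsection{The model}
Let $d\in\{1,2,3\}$, $\mu\in\R$ and $T>0$. For an open set $\Lambda\subset\R^d$, let
$h=-\nabla^2-\mu$ on $L^2(\Lambda)$ with Dirichlet conditions. For bounded $\Lambda$,
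a state is an operator
\[
 \Gamma=\begin{pmatrix}\gamma_+&\alpha\\ \alpha^*&1-\gamma_-\end{pmatrix}
 \quad\text{with}\quad 0\le\Gamma\le1,\qquad \Tr(1-\nabla^2)\gamma_\pm<\infty .
\]
The BCS functional is
\begin{equation}\label{eq:F}
 \boxed{\FF(\Gamma)=\frac12\Tr h(\gamma_++\gamma_-)
 +\frac T2\Tr\bigl[\Gamma\ln\Gamma+(1-\Gamma)\ln(1-\Gamma)\bigr]
 -\la\alpha,V\alpha\ra}
\end{equation}
We identify operators with their kernels, $\la\cdot,\cdot\ra$ is the Hilbert--Schmidt
product, and $V$ multiplies a kernel by $V(x-y)$. On singlet states, defined by
$\gamma_-=\overline{\gamma_+}$ and $\alpha(x,y)=\alpha(y,x)$, this is the functional
of \cite{FHSS}. The minimizers will turn out to be singlet states, so our theorem
holds with or without this restriction.

\subsection{The normal state and its Hessian}
The normal state $\Gamma_0$ has $\alpha=0$ and $\gamma_\pm=(1+e^{h/T})^{-1}$. With
$\omega$ running over $\pi T(2\Z+1)$, set
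\begin{equation}\label{eq:Pi}
 \Pi_T(s,t)=\frac{\tanh\frac s{2T}+\tanh\frac t{2T}}{2(s+t)}
 =T\sum_\omega\frac1{(s-i\omega)(t+i\omega)}
 =\frac1{4T}\int_0^1\sech^2\frac{vs-(1-v)t}{2T}\dd v .
\end{equation}
Let $\LL_T^\Lambda=\Pi_T(h_x,h_y)$ and $K_T^\Lambda=(2\LL_T^\Lambda)^{-1}$ on
$L^2(\Lambda\times\Lambda)$. The Hessian at $\Gamma_0$ is $K_T^\Lambda-V$. Its
translation-invariant counterpart is $K_T-V$ on $L^2(\R^d)$, where
$K_T(p)=\xi/\tanh(\xi/2T)$ and $\xi=\xi(p)=p^2-\mu$. The bulk critical temperature is
$T_c=\inf\{T>0:K_T-V\ge0\}$ \cite{HHSS}.

\subsection{Assumption on the interaction}
\begin{asptn}\label{as:V}
We have $2V=f*f$, where $f\ge0$ is bounded, radial, nonzero and supported in a ball
$B(0,a)$. Moreover, $T_c>0$.
\end{asptn}

The condition $T_c>0$ is automatic for $\mu>0$ \cite{HHSS,HLR}. Since $\widehat V>0$
almost everywhere, the Perron--Frobenius theorem shows that $\ker(K_{T_c}-V)$ is
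spanned by a real radial function $\alpha_*$ with $\widehat\alpha_*>0$. We normalize
$\int2V\alpha_*^2=1$ and put
\[
 t(p)=\int2V(x)\alpha_*(x)e^{-ip\cdot x}\dd x,\qquad
 \pi_k(p)=\Pi_{T_c}\bigl(\xi(p+\tfrac k2),\xi(p-\tfrac k2)\bigr).
\]
With all integrals taken against $(2\pi)^{-d}\dd p$, the GL coefficients are
\[
 b_1=-\frac1{2d}\nabla_k^2\Big|_{k=0}\int t^2\pi_k,\qquad
 b_2=\frac1{4T_c}\int t^2\sech^2\frac\xi{2T_c},\qquad
 b_3=T_c\sum_\omega\int\frac{t^4}{(\xi^2+\omega^2)^2}.
\]
They are positive; for $b_1$ see Lemma~\ref{lem:bulk}. The GL equation with parameter
$D\in\R$ is
\begin{equation}\label{eq:GL}
 -b_1\nabla^2\psi-b_2D\psi+b_3\psi^3=0 .
\end{equation}

\subsection{Attractive and repulsive walls}
Let $\HH=\{x_d>0\}$. We call the wall \emph{attractive} if $K_{T_c}^\HH-V$ has
negative spectrum. We call it \emph{repulsive} if for every $\rho>0$ there is $c>0$
with
\begin{equation}\label{eq:rep}
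 K_{T_c}^\HH-V\ge c\,\1_{\{x_d<\rho\}}V .
\end{equation}
In the remaining, resonant, case the operator is nonnegative, but an arbitrarily
small increase of the interaction in some boundary layer creates negative spectrum.

Roos and Seiringer \cite[Theorems 1.3 and 1.4]{RS} proved that the wall is attractive
for $V=\lambda f*f$ and all sufficiently small $\lambda>0$ in the following cases:
$d=2$ and $\mu>0$; $d=1$, $\mu>0$ and $\widehat f(2\sqrt\mu)\ne0$; $d=3$ and $\mu>0$
sufficiently small. Appendix~\ref{app:rep} gives repulsive walls.

\subsection{Main result}
\begin{thm}[GL theory with boundary]\label{thm:main}
Suppose Assumption~\ref{as:V} holds. Let $\Omega\subset\R^d$ be bounded, open and
connected, with $C^2$ boundary, and let $D\in\R$. For large $L$, the functional $\FF$
on $\Lambda=L\Omega$ at $T=T_c(1-DL^{-2})$ has a minimizer $\Gamma_L$, unique up to a
constant phase of $\alpha_L$. It is a singlet state, and the phase can be chosen so
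that $\alpha_L\ge0$ as an operator.

If the wall is attractive or repulsive, there is a solution $\psi\ge0$ of
\eqref{eq:GL} in $\Omega$ such that, for every compact $K\subset\Omega$,
\begin{equation}\label{eq:conv}
 \lim_{L\to\infty}L^{-d}\int_{LK}\int_{\R^d}
 \bigl|L\alpha_L(x,y)-\psi(x/L)\alpha_*(x-y)\bigr|^2\dd y\dd x=0 .
\end{equation}
It is determined as follows.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the wall is attractive, $\psi$ is the unique positive solution of
\eqref{eq:GL} that tends to $+\infty$ at $\partial\Omega$. It satisfies
$\dist(x,\partial\Omega)\psi(x)\to\sqrt{2b_1/b_3}$ as $x\to\partial\Omega$.
\item If the wall is repulsive, $\psi$ is the unique nonnegative minimizer in
$H_0^1(\Omega)$ of
\[
 \mathcal E(\psi)=\frac12\int_\Omega
 \Bigl(b_1|\nabla\psi|^2-b_2D|\psi|^2+\frac{b_3}2|\psi|^4\Bigr),
\]
and $\FF(\Gamma_L)-\FF(\Gamma_0)=L^{d-4}\bigl(\mathcal E(\psi)+o(1)\bigr)$.
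\end{enumerate}
For a resonant wall, every sequence $L\to\infty$ still has a subsequence along which
\eqref{eq:conv} holds with some solution $\psi\ge0$ of \eqref{eq:GL}.
\end{thm}

\subsection{Proof strategy}
\paragraph*{Step 1: Duality and positivity}
The Legendre--Fenchel transform turns $\FF$ into a functional of a field $\phi(z)$,
which is the pair wave function seen through a window centered at $z$. At the
minimizer each $\phi(z)$ is a nonnegative operator, and $\phi=M_\phi\phi$ for a
positivity preserving linear operator $M_\phi\le1$ (Proposition~\ref{prop:min}).

\paragraph*{Step 2: The interior}
On nonnegative fields the entire nonlinear part of the gap equation has a sign.
Localizing the resulting coercivity shows that $\phi$ has average size $O(1/r)$ at
distance $r$ from the wall, whatever happens at the wall
(Proposition~\ref{prop:KO}). This is a microscopic form of the Keller--Osserman bound
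\cite{Ke,Os}. It yields \eqref{eq:GL} on every large scale
(Proposition~\ref{prop:int}).

\paragraph*{Step 3: A repulsive wall}
Condition \eqref{eq:rep} implies a Hardy inequality on $L\Omega$
(Proposition~\ref{prop:hardy}), which forces the limit into $H_0^1(\Omega)$.

\paragraph*{Step 4: An attractive wall}
The inequality $M_\phi\le1$ prevents $\phi$ from vanishing near any boundary point. A
maximum principle carries a lower bound of order $1/r$ from distance $r$ to distance
$2r$, and so up to the macroscopic scale (Proposition~\ref{prop:growth}).

\subsection{Organization of the paper}
Section~\ref{sec:dual} contains Step~1 and the locality estimates.
Section~\ref{sec:lin} studies the linearized problem. Section~\ref{sec:nonlin} treats
the nonlinear equation and proves the theorem. Appendix~\ref{app:large} recalls the
facts needed about divergent solutions of \eqref{eq:GL}, and Appendix~\ref{app:rep}
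verifies \eqref{eq:rep} at low density.

\section{The dual functional and its minimizer}\label{sec:dual}

Operators on $L^2(\Lambda)$ are extended by zero to $L^2(\R^d)$. A gap is a bounded
operator $\Delta$; it enters through its compression to $L^2(\Lambda)$. Define
\[
 H_\Delta=\begin{pmatrix}h&-\Delta\\-\Delta^*&-h\end{pmatrix},\qquad
 \Gamma_\Delta=(1+e^{H_\Delta/T})^{-1},\qquad \alpha[\Delta]=(\Gamma_\Delta)_{12}.
\]
Suppressing the index $\omega$, we write $R=(h-i\omega)^{-1}$,
$G=(H_\Delta-i\omega)^{-1}$, $u=G_{11}$ and $F=-G_{12}$. All four have norm at most
$|\omega|^{-1}$. The partial fraction expansion of $\tanh$ and the resolvent identity
give
\begin{gather}
 \alpha[\Delta]=T\sum_\omega F,\qquad \LL^\Lambda_T\Delta=T\sum_\omega R\Delta R^*,\notag\\
 F=-R\Delta G_{22}=R(\Delta+\Delta G_{21}\Delta)R^*,\qquad
 (1+R\Delta R^*\Delta^*)F=R\Delta R^*.\label{eq:res}
\end{gather}
The operator $1+R\Delta R^*\Delta^*$ is invertible by the Schur complement formula.

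Let $g=\sqrt f$ and $\Sigma=\{f>0\}$, and let $\mathfrak H$ be the space of
Hilbert--Schmidt operators on $L^2(\Sigma)$. A \emph{field} is an element of
$L^2_{\rm loc}(\R^d;\mathfrak H)$. With $\tau_z$ the translation by $z$, set
\[
 (J\alpha)(z)=g\,\tau_z^*\alpha\tau_z\,g,\qquad
 J^*\phi=\int\tau_z\,g\phi(z)g\,\tau_z^*\dd z .
\]
Both maps preserve positivity. With $f_z=f(\cdot-z)$ we have
\begin{equation}\label{eq:JJ}
 J^*J\alpha=\int f_z\alpha f_z\dd z=2V\alpha .
\end{equation}
Adjoints, absolute values, positive and negative parts, and inequalities of fields
are taken in the operator sense at each $z$. Inequalities between operators acting
\emph{on} fields are meant as quadratic forms on $L^2(\R^d;\mathfrak H)$. For
$i\in\Z^d$ let $Q_i$ be the unit cube centered at $i$, $\1_i$ its indicator, and
$|\phi|_i=\|\1_i\phi\|$. By a \emph{solution} we mean a field $\phi\ge0$ with
$\sup_i|\phi|_i<\infty$ that satisfies the gap equation
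\begin{equation}\label{eq:gap}
 \phi=\TT(\phi):=J\alpha[J^*\phi].
\end{equation}

Let $\FF_0$ denote \eqref{eq:F} with $V=0$. As in \cite{LR}, we introduce the inner
problem and its transform,
\[
 \mathcal G(\alpha)=2\inf_{\Gamma_{12}=\alpha}\bigl(\FF_0(\Gamma)-\FF_0(\Gamma_0)\bigr),
 \qquad P(\Delta)=\sup_\alpha\bigl\{2\re\la\Delta,\alpha\ra-\mathcal G(\alpha)\bigr\}.
\]

\begin{lemma}[Dual functional]\label{lem:dual}
Let $\Lambda$ be bounded. For Hilbert--Schmidt $\Delta$,
\begin{equation}\label{eq:P}
 P(\Delta)=T\sum_\omega\ln\bigl|\det(1+R\Delta R^*\Delta^*)\bigr| .
\end{equation}
The function $P$ is convex and smooth. Its gradient $2\alpha[\,\cdot\,]$ maps bounded
sets to precompact sets. The functional
\[
 \RR(\phi)=\|\phi\|^2-P(J^*\phi),\qquad\phi\in L^2(\R^d;\mathfrak H),
\]
is bounded below by $\frac12\|\phi\|^2-C$ and attains its minimum, which equals
$2(\inf\FF-\FF(\Gamma_0))$. Its minimizers satisfy \eqref{eq:gap}, and the
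corresponding states $\Gamma_{J^*\phi}$ are exactly the minimizers of $\FF$.
\end{lemma}

\begin{proof}
We have $G_{11}-R=R\Delta G_{22}\Delta^*R$ and
$\|(1-\nabla^2)^{1/2}R\|\le C|\omega|^{-1/2}$, and similarly for $G_{22}$. Summing
over $\omega$ shows that $\Gamma_\Delta$ is a state. The Gibbs variational principle
for quadratic fermionic Hamiltonians \cite{BLS,HS} says that it is the unique
minimizer of $\FF_0(\Gamma)-\re\la\Delta,\Gamma_{12}\ra$. Hence $P$ is finite and
convex, with subgradient $2\alpha[\Delta]$. The $n$th derivative of $F$ in $\Delta$
is $O(|\omega|^{-n-1})$, so this subgradient is smooth and is the gradient.
Integrate $2\re\la\Delta,\alpha[s\Delta]\ra$ over $0\le s\le1$, using the last
identity in \eqref{eq:res}. This gives \eqref{eq:P}. Precompactness follows from the
middle identity in \eqref{eq:res}, because $R$ is compact.

We have $\alpha\alpha^*\le\gamma_+$, and $\FF_0$ is bounded below for every chemical
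potential. Thus $\mathcal G(\alpha)\ge k\|\alpha\|_2^2-C_k$ and
$P(\Delta)\le k^{-1}\|\Delta\|_2^2+C_k$ for every $k>0$. This gives the lower bound
on $\RR$. If $\Delta_n\rightharpoonup\Delta$, then
$P(\Delta_n)-P(\Delta)\le2\re\la\alpha[\Delta_n],\Delta_n-\Delta\ra\to0$. So $\RR$ is
weakly lower semicontinuous and has a minimizer. Finally, consider
\[
 2\bigl(\FF_0(\Gamma)-\FF_0(\Gamma_0)\bigr)-2\re\la\phi,J\Gamma_{12}\ra+\|\phi\|^2 .
\]
Its minimum over $\phi$ is $2(\FF(\Gamma)-\FF(\Gamma_0))$ by \eqref{eq:JJ}. Its
minimum over $\Gamma$ is $\RR(\phi)$, attained only at $\Gamma_{J^*\phi}$. The
remaining claims follow.
\end{proof}

For a self-adjoint field $\phi$, take $\Delta=J^*\phi$ and define
\[
 \mathcal K_\Delta Z=T\sum_\omega(uZu^*+FZF),\qquad M_\phi=J\mathcal K_\Delta J^*,
\]
\[
 A_T^\Lambda=J\LL_T^\Lambda J^*,\qquad N^\Lambda(\phi)=A_T^\Lambda\phi-\TT(\phi).
\]
We abbreviate $A_T=A_T^{\R^d}$, $A=A_{T_c}$ and $N=N^{\R^d}$.

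We shall use twice the following irreducibility property. \emph{Let $\Lambda$ be
connected, and let $v=f$ or $v=\1_\Sigma$. A bounded operator on $L^2(\Lambda)$ that
commutes with $R$ and with almost every translate of $v$ is a scalar.} Indeed,
integrating the translates against $e^{ik\cdot z}$ shows that it commutes with
$e^{ik\cdot x}$ for small $k$, hence for all $k$. It is therefore a multiplication
operator. It also commutes with $e^{-h}$, whose kernel is strictly positive, so it is
constant.

\begin{lemma}[Nonnegative gaps]\label{lem:pos}
Let $\phi\ge0$, $\sup_i|\phi|_i<\infty$ and $\Delta=J^*\phi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M_\phi$ is self-adjoint and preserves positivity, $F\ge0$, and
$\TT(\phi)=M_\phi\phi$. In a self-adjoint direction $Z$, the derivative of
$\alpha[\,\cdot\,]$ at $\Delta$ is $T\sum_\omega(uZu^*-FZF)$.
\item If $\phi\in L^2$, put $X=\Delta^{1/2}R\Delta^{1/2}$ and $Y=XX^*$. Then
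\begin{equation}\label{eq:sign}
 \la\phi,N^\Lambda(\phi)\ra=T\sum_\omega\Tr\frac{Y^2}{1+Y}\ge0 .
\end{equation}
If in addition $\Lambda$ is bounded and $\phi$ is a solution, then
\begin{equation}\label{eq:energy}
 \RR(\phi)=-T\sum_\omega\Tr\Bigl[\ln(1+Y)-\frac Y{1+Y}\Bigr].
\end{equation}
\item If $\Lambda$ is connected and $\phi$ is a nonzero solution, then $\Delta$ and
$\alpha[\Delta]$ are injective on $L^2(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For self-adjoint $\Delta$, the Pauli matrix $\sigma_2$ anticommutes with
$H_\Delta$. Hence $\sigma_2G\sigma_2=-G^*$, which gives $G_{22}=-u^*$ and $F=F^*$.
Replacing $\omega$ by $-\omega$ turns $u$ into $u^*$, so $\mathcal K_\Delta$ is
self-adjoint. The first row of $G(H_\Delta-i\omega)=1$ gives
\begin{equation}\label{eq:uF}
 u=R-F\Delta R,\qquad F=u\Delta R^* .
\end{equation}
Therefore $u\Delta u^*=u\Delta R^*(1-\Delta F)=F-F\Delta F$. Thus
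$F=u\Delta u^*+F\Delta F\ge0$ and $\alpha[\Delta]=\mathcal K_\Delta\Delta$. The
derivative is read off from $\delta G=-G\,\delta H\,G$.

(b) By \eqref{eq:res}, $\Delta^{1/2}F\Delta^{1/2}=Y(1+Y)^{-1}$. Taking traces gives
\eqref{eq:sign}. For a solution, $\|\phi\|^2=\la\Delta,\alpha[\Delta]\ra$, and
\eqref{eq:P} gives \eqref{eq:energy}.

(c) Write $\alpha=\alpha[\Delta]\ge0$. By \eqref{eq:JJ},
$f_z\ker\Delta\subset\ker\alpha$. Integration over $z$ gives
$\ker\Delta\subset\ker\alpha$. If $\alpha\varphi=0$, then $F\varphi=0$ for each
$\omega$, and \eqref{eq:res} gives $\Delta R^*\varphi=0$. Letting $\omega\to\infty$
yields $\Delta\varphi=0$. So the two kernels coincide and are invariant under $f_z$,
$R$ and $R^*$. By irreducibility they are trivial.
\end{proof}

Step~2 of the next proof is a determinantal version of Lieb's spin reflection
positivity \cite{Lieb}.

\begin{prop}[Structure of the minimizer]\label{prop:min}
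Let $\Lambda$ be bounded and connected. Then $\RR$ has exactly one nonnegative
minimizer $\phi$, and all minimizers have the form $e^{i\vartheta}\phi$. Moreover,
$M_\phi\le1$, and $\Gamma_{J^*\phi}$ is a singlet state.
\end{prop}

\begin{proof}
\emph{Step 1: there is at most one nonzero solution.}
We work in the real Hilbert space of self-adjoint fields. Let $\phi_1\ne0$ be a
solution and $\eps\ge0$. The map $\TT_\eps=\TT+\eps\phi_1$ preserves the cone of
nonnegative fields. Let $\phi\ne0$ be a fixed point in the cone. Then
$\Delta=J^*\phi$ is injective on $L^2(\Lambda)$ by Lemma~\ref{lem:pos}(c), and
$M_\phi\phi\le\phi$.

The operator $M_\phi$ is compact and satisfies
$\la W,M_\phi W\ra\le\la|W|,M_\phi|W|\ra$. Hence its largest eigenvalue $\nu>0$ has
an eigenvector $W\ge0$, and
\[
 0<\Tr\bigl(\Delta\,\mathcal K_\Delta J^*W\bigr)=\nu\la W,\phi\ra
 =\la W,M_\phi\phi\ra\le\la W,\phi\ra .
\]
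Thus $M_\phi\le1$. The derivative $\TT'(\phi)$ is compact, and it is nonnegative
because $P$ is convex. By Lemma~\ref{lem:pos}(a),
\[
 \la W,(M_\phi-\TT'(\phi))W\ra=2T\sum_\omega\|F^{1/2}(J^*W)F^{1/2}\|_2^2 .
\]
By \eqref{eq:res}, $F$ is injective on $L^2(\Lambda)$. So the right side vanishes
only if the compression of $J^*W$ vanishes, and then $\TT'(\phi)W=0$. We conclude
that $\|\TT'(\phi)\|<1$. Thus $\TT_\eps$ is a strict contraction near each of its
nonzero fixed points in the cone.

Let $\eps>0$ and $\RR_\eps=\RR-2\eps\la\phi_1,\cdot\ra$. Convexity of $P$ gives
$\RR_\eps(\TT_\eps W)\le\RR_\eps(W)-\|\TT_\eps W-W\|^2$. Every orbit of $\TT_\eps$ in
the cone is therefore bounded, hence precompact, and accumulates at a fixed point. By
local contractivity it converges to that point. The basins of attraction are
relatively open and partition the connected cone, so there is only one fixed point.
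Two distinct nonzero solutions would give two fixed points for small $\eps$, by the
contraction principle. This proves the claim.

\emph{Step 2: minimizers are nonnegative up to a phase.}
Let $\phi\ne0$ be a minimizer. By polar decomposition, $\phi(z)=v_1(z)v_2(z)^*$ with
$v_1v_1^*=|\phi^*|$ and $v_2v_2^*=|\phi|$. Define
$S_l:L^2(\R^d;L^2(\Sigma))\to L^2(\R^d)$ by
$S_l\varphi=\int\tau_zg\,v_l(z)\varphi(z)\dd z$. Then
\[
 J^*\phi=S_1S_2^*,\qquad J^*|\phi^*|=S_1S_1^*,\qquad J^*|\phi|=S_2S_2^* .
\]
The operators $X_l=S_l^*RS_l$ are Hilbert--Schmidt, and the determinant in
\eqref{eq:P} equals
\[
 \det(1+X_1X_2^*)=\sum_{n\ge0}\Tr\bigl[(\wedge^nX_1)(\wedge^nX_2)^*\bigr].
\]
By Cauchy--Schwarz, its squared modulus is at most
$\det(1+X_1X_1^*)\det(1+X_2X_2^*)$. The terms $n=0,1$ show that equality forces
$X_1=X_2$. It follows that $2\RR(\phi)\ge\RR(|\phi^*|)+\RR(|\phi|)$. Hence $|\phi^*|$
and $|\phi|$ are minimizers, and $X_1=X_2$ for every $\omega$.

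By Lemma~\ref{lem:pos}(c), the range of $S_l$ is a dense subspace of $L^2(\Lambda)$,
and that of $\tau_zg\,v_l(z)$ is a dense subspace of $L^2((z+\Sigma)\cap\Lambda)$.
Letting $\omega\to\infty$ gives $S_1^*S_1=S_2^*S_2$. So $S_1=US_2$ for a unitary $U$
on $L^2(\Lambda)$, and $X_1=X_2$ shows that $U$ commutes with $R$. Since
$\tau_zg\,v_1(z)=U\tau_zg\,v_2(z)$ for almost every $z$, it also commutes with
$\1_{z+\Sigma}$. By irreducibility, $U=e^{i\vartheta}$, and
$\phi=e^{i\vartheta}|\phi|$.

\emph{Step 3: conclusion.}
If a nonzero solution exists, it has negative energy by \eqref{eq:energy}, and
Steps~1 and~2 apply. Otherwise $0$ is the only minimizer, and $M_0=A_T^\Lambda\le1$
follows from $\RR\ge0$. By uniqueness, $\phi$ and $\Gamma=\Gamma_{J^*\phi}$ have real
kernels. Together with $\sigma_2\Gamma\sigma_2=1-\Gamma$, this shows that $\Gamma$ is
a singlet state.
\end{proof}

\subsection{Locality}
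From now on $T_c/2\le T\le2T_c$. We write $\delta(z)=\dist(z,\R^d\setminus\Lambda)$
and, for a nonnegative sequence $s$, $\{s\}_i=\sum_je^{-\kappa|i-j|}s_j$. The cubic
part of $N^\Lambda$ is given by
\[
 \mathcal C(\phi_1,\phi_2,\phi_3)
 =T\sum_\omega J\bigl[R(J^*\phi_1)R^*(J^*\phi_2)R(J^*\phi_3)R^*\bigr].
\]

\begin{lemma}[Local estimates]\label{lem:loc}
There are $m_0,C,\kappa>0$, independent of $\Lambda$ and $T$, such that every
solution obeys $\sup_i|\phi|_i\le m_0$, and such that the following holds for all
self-adjoint fields obeying this bound.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\1_iA_T^\Lambda\1_j\|\le Ce^{-\kappa|i-j|}$ and
$\|\1_i(A_T^\Lambda-A_T)\1_j\|\le Ce^{-\kappa(|i-j|+\delta(i))}$.
\item $\|\1_i(M_\phi-A_T^\Lambda)\1_j\|\le Ce^{-\kappa|i-j|}\{|\phi|^2\}_i$.
\item $|\mathcal C(\phi_1,\phi_2,\phi_3)|_i\le C\prod_l\{|\phi_l|\}_i$,
$|N^\Lambda(\phi)|_i\le C\{|\phi|^3\}_i$ and
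$|N^\Lambda(\phi)-\mathcal C(\phi,\phi,\phi)|_i\le C\{|\phi|^5\}_i$.
\item If $(\Lambda,\phi)$ and $(\Lambda',\phi')$ agree on $B(i,\ell)$, then
\[
 |A_T^\Lambda\phi-A_T^{\Lambda'}\phi'|_i+|N^\Lambda(\phi)-N^{\Lambda'}(\phi')|_i
 \le Ce^{-\kappa\ell}.
\]
\end{enumerate}
Each field in \textup{(c)} and \textup{(d)} is defined as $JZ$ for an operator $Z$,
and the same bounds hold for $\|\1_iZ\|_2$.
\end{lemma}

\begin{proof}
By domain monotonicity of the Green function,
\begin{equation}\label{eq:HS}
 \|\1_iR\|_2\le C\|\1_i(-\nabla^2+|\omega|)^{-1}\|_2\le C|\omega|^{-1/4}.
\end{equation}For a solution, $\|\alpha[\Delta]\|\le1$, so $\|\Delta\|\le\|f\|_2^2$ by
\eqref{eq:JJ}. Thus $\|\1_iF\|_2\le C|\omega|^{-5/4}$, which gives $m_0$.

Now write $\Delta=\sum_j\Delta_j$ with $\Delta_j=J^*(\1_j\phi)$. The kernel of
$\Delta_j$ is supported within distance $a$ of $Q_j$ in both variables, and
$\|\Delta_j\|_2\le C|\phi|_j$. In particular $\|\Delta\|\le C\sup_j|\phi|_j$ and
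$\|\nabla G\|\le C$. We use the Combes--Thomas argument \cite{CT}. Let $\varphi$ be
bounded, with first and second derivatives bounded by $\kappa_0\le1$. Then
$\|(e^\varphi H_\Delta e^{-\varphi}-H_\Delta)G\|\le C\kappa_0$. For small $\kappa_0$
this gives $\|e^\varphi Ge^{-\varphi}\|\le2/|\omega|$. After decreasing $\kappa_0$,
\begin{equation}\label{eq:CT}
 \|\1_iG\1_j\|\le C|\omega|^{-1}e^{-\kappa_0|i-j|}.
\end{equation}
In the situation of (d), with $\ell$ large, take a smooth cutoff $\chi$ that equals
$1$ on $B(i,\ell/3)$ and is supported in $B(i,\ell/2)$. Then
$\chi G'-G\chi=G[H_\Delta,\chi]G'$, and \eqref{eq:CT} gives
\begin{equation}\label{eq:geo}
 \|\1_i(G-G')\|\le C|\omega|^{-1}e^{-c\ell}.
\end{equation}
Both estimates apply also to $R$ and to the adjoints.

The second bound in (a) follows from the first and \eqref{eq:geo} by taking a
geometric mean. For (d), write $F=\sum_jR\Delta_ju^*$ and
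$R\Delta R^*=\sum_jR\Delta_jR^*$. Use \eqref{eq:geo} at $i$ and near $j$ if
$|i-j|\le\ell/2$, and \eqref{eq:CT} otherwise.

By \eqref{eq:res} and \eqref{eq:uF}, every other quantity in the lemma is a sum of
alternating products of factors $\Delta_{j_l}$ and at least two resolvents. In (b),
each product contains two gap factors besides the argument. In (c), it contains three
or five. By \eqref{eq:CT}, a product with $n\le5$ such factors, localized at $i$, has
Hilbert--Schmidt norm at most
\[
 C\omega^{-2}e^{-\kappa_0(|i-j_1|+\dots+|j_{n-1}-j_n|)}\prod_l\|\Delta_{j_l}\|_2
 \le C\omega^{-2}\prod_le^{-\kappa_0|i-j_l|/5}\|\Delta_{j_l}\|_2 .
\]
Sum over $\omega$ and the $j_l$, and use $\{s\}_i^n\le C\{s^n\}_i$.
\end{proof}

We also record the IMS formula. For a real function $\chi$ of $z$ and a self-adjoint
operator $B$ on fields,
\begin{equation}\label{eq:IMS}
\begin{gathered}
 \chi B\chi=\tfrac12(\chi^2B+B\chi^2)-\tfrac12[\chi,[\chi,B]],\\
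 \|\1_i[\chi,[\chi,B]]\1_j\|
 \le4\bigl(\operatorname{osc}_{Q_i\cup Q_j}\chi\bigr)^2\|\1_iB\1_j\|.
\end{gathered}
\end{equation}
The bound follows by subtracting a constant from $\chi$. Finally, the last formula in
\eqref{eq:Pi} shows that $A_T^\Lambda$ is smooth in $T$ in operator norm, uniformly
in $\Lambda$.

\section{The linear problem: bulk and wall}\label{sec:lin}

Let $e\in\mathfrak H$ have kernel $g(x)\alpha_*(x-y)g(y)$. Then $e\ge0$ and
$\|e\|=1$. Fix a mollifier $0\le\beta\in C_c^\infty(B(0,1))$ and set
\[
 \Q(\phi)=\la\phi,(1-A)\phi\ra,\qquad\widetilde\phi=\beta*\la e,\phi(\cdot)\ra .
\]
The next proof adapts the two-projection argument of \cite{FHSS}.

\begin{lemma}[The bulk operator]\label{lem:bulk}
For $\phi\in L^2(\R^d;\mathfrak H)$,
\begin{equation}\label{eq:Q}
 \|\nabla\widetilde\phi\|^2+\|\phi-\widetilde\phi e\|^2\le C\Q(\phi).
\end{equation}
The operator $A$ is a Fourier multiplier $\widehat A(k)$, and $b_1>0$. There is an
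$\mathfrak H$-valued quadratic polynomial $\mathsf p$ with $\mathsf p(0)=e$ and
\begin{equation}\label{eq:corr}
 \|(1-\widehat A(k))\mathsf p(k)-b_1k^2e\|\le C|k|^3\qquad(k\in\R^d).
\end{equation}
\end{lemma}

\begin{proof}
The map $J$ sends the kernel $e^{ik\cdot(x+y)/2}v(x-y)$ to the field
$e^{ik\cdot z}J_kv$, where
\[
 (J_kv)(x,y)=g(x)g(y)e^{ik\cdot(x+y)/2}v(x-y),\qquad J_k^*J_k=2V .
\]
Hence $\widehat A(k)=J_k\pi_k(-i\nabla)J_k^*$. This family is compact and smooth in
$k$. Its nonzero spectrum is that of $(2V)^{1/2}\pi_k(-i\nabla)(2V)^{1/2}$. By the
Birman--Schwinger principle, $1-\widehat A(0)\ge c_0(1-|e\ra\la e|)$ for some
$c_0>0$, and $\widehat A(0)e=e$.

The series in \eqref{eq:Pi} gives $2\Pi_T(s,t)\le\Pi_T(s,s)+\Pi_T(t,t)$. Therefore
\[
 2\widehat A(k)\le e^{ik\cdot x}\widehat A(0)e^{-ik\cdot x}
 +e^{ik\cdot y}\widehat A(0)e^{-ik\cdot y}.
\]
Let $P_1,P_2$ be the projections onto $e^{ik\cdot x}e$ and $e^{ik\cdot y}e$. We get
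\[
 \frac2{c_0}\bigl(1-\widehat A(k)\bigr)\ge2-P_1-P_2
 \ge1-\Bigl|\int2V\alpha_*^2e^{ik\cdot x}\dd x\Bigr|\ge c\min\{k^2,1\},
\]
since $2V\alpha_*^2$ is a probability density. As
$\|P_1-|e\ra\la e|\|\le C\min\{|k|,1\}$, we also have
$1-|e\ra\la e|\le C(1-\widehat A(k))$. These two bounds imply \eqref{eq:Q}.

Since $\pi_k=\pi_{-k}$, first-order perturbation theory gives
$\int t^2\pi_k+O(k^4)=1-b_1k^2+O(k^4)$ for the largest eigenvalue of $\widehat A(k)$.
Hence $b_1>0$. Take for $\mathsf p$ the second-order Taylor polynomial of a smooth
family of corresponding eigenvectors.
\end{proof}

To pass to a length scale $r\ge1$, we use
\[
 \|W\|_{p,r}=\Bigl(r^{-d}\sum_i|W|_i^p\Bigr)^{1/p},\qquad
 \la\cdot,\cdot\ra_r=r^{-d}\la\cdot,\cdot\ra,\qquad \Q_r=r^{2-d}\Q .
\]
For a sequence $r=r_n\to\infty$ and a scalar function $w$, we say that $W_n\to w$
\emph{at scale $r$} if $\|W_n-w(\cdot/r)e\|_{p,r}\to0$ for $p=2$ and $p=4$. Note that
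$\|w(\cdot/r)e\|_{p,r}\le\|w\|_p$ for $p\ge2$.

\begin{lemma}[Large-scale limits]\label{lem:scale}
Let $r=r_n\to\infty$ and $r^2(1-T_n/T_c)\to D$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $S$ be bounded. Fields supported in $rS$ satisfy
$\|W\|_{p,r}^2\le C_S\Q_r(W)$ for $2\le p\le6$. A sequence of such fields with
bounded $\Q_r$ has a subsequence converging at scale $r$ to some $w\in H^1(\R^d)$
that vanishes outside $S$.
\item For real $\zeta\in C_c^\infty(\R^d)$ there are self-adjoint fields $\zeta_r$,
supported in $r\operatorname{supp}\zeta$, with $\zeta_r(r\,\cdot)\to\zeta e$
uniformly and $\Q_r(\zeta_r)\le C$. If $W_n\to w$ at scale $r$, they satisfy
\[
 r^2\la\zeta_r,(1-A_{T_n})W_n\ra_r\to\int(-b_1\nabla^2\zeta-b_2D\zeta)w .
\]
\item If $\Lambda=\R^d$, and self-adjoint fields $W_n,W_n'$ converge to $w,w'$ at
scale $r$, then $\la W_n',\mathcal C(W_n,W_n,W_n)\ra_r\to b_3\int w'w^3$.
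\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:Q}, the Poincar\'e, Sobolev and Rellich theorems apply to
$\widetilde W(r\,\cdot)$. The remainder satisfies
\[
 \|W-\widetilde We\|_{p,r}\le r^{-d/p}\|W-\widetilde We\|
 \le Cr^{d/2-d/p-1}\Q_r(W)^{1/2}.
\]
The exponent is nonpositive for $p\le6$ and negative for $p\le4$.

(b) Take the self-adjoint part of the field
$\zeta_r(r\,\cdot)=\mathsf p(-i\nabla/r)\zeta$. By \eqref{eq:corr}, and since $A$
commutes with taking adjoints, $r^2((1-A)\zeta_r)(r\,\cdot)\to-b_1(\nabla^2\zeta)e$
in $L^2$. Moreover, $r^2(A_{T_n}-A)\to-DT_c\partial_TA_T|_{T_c}$ in norm. The limit
has a continuous symbol, whose expectation in $e$ at $k=0$ is $b_2D$.

(c) By Lemma~\ref{lem:loc}(c), the quadrilinear form is bounded with respect to
$\|\cdot\|_{4,r}$. We may thus assume $W_n=w(\cdot/r)e$ and $W_n'=w'(\cdot/r)e$ with
$w,w'\in C_c^\infty$. On the cube $Q_i$, replacing $w(\cdot/r)$ by the constant
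$w(i/r)$ in the arguments of $\mathcal C$ costs $O(1/r)$. For the constant field we
have $J^*e=t(-i\nabla)$, so $\la e,\mathcal C(e,e,e)\ra_{\mathfrak H}\to b_3$.
\end{proof}

The model is covariant under rigid motions, which fix $e$. We call $(\Lambda_n)$ a
\emph{boundary sequence} if $\Lambda_n$ is congruent to $L_n\Omega$, $L_n\to\infty$,
$0\in\partial\Lambda_n$, and the inner normal at $0$ is that of $\HH$.

\begin{lemma}[The flat limit]\label{lem:flat}
Let $(\Lambda_n)$ be a boundary sequence.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\1_B(A_{T_c}^{\Lambda_n}-A_{T_c}^\HH)\|\to0$ for every ball $B$.
\item Let $\phi_n$ be solutions on $\Lambda_n$ at temperatures $T_n\to T_c$. A
subsequence converges in $L^2_{\rm loc}$ to a solution $\phi$ on $\HH$ at $T_c$, and
$M_{\phi_n}\to M_\phi$ strongly.
\end{enumerate}
\end{lemma}

\begin{proof}
All frequency sums converge uniformly, so we fix the index of $\omega$. For
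$\varphi\in L^2(\R^d)$, any weak $H^1$ limit of $R_n\varphi$ vanishes outside $\HH$
and solves the resolvent equation in $\HH$. It is therefore $R\varphi$. The norms
converge because $\omega\|R\varphi\|^2=\im\la\varphi,R\varphi\ra$. Thus $R_n\to R$
and $R_n^*\to R^*$ strongly. Since the $R_n$ are uniformly bounded from $L^2$ to
$H^1$, Rellich's theorem gives $\|\1_B(R_n-R)\|\to0$. This proves (a).

By \eqref{eq:res}, $\1_BF_n\1_B=(\1_BR_n)Z_n(\1_BR_n)^*$ with $\|Z_n\|\le C$. By
\eqref{eq:HS} and the norm convergence just shown, this sequence is precompact in
Hilbert--Schmidt norm. So a subsequence of $\phi_n$ converges locally to some
$\phi\ge0$, and $\Delta_n\to\Delta=J^*\phi$ strongly. Let $G^0$ denote the resolvent
at zero gap. The identity
\[
 G_n-G=(1+G_n\Delta_n\sigma_1)(G_n^0-G^0)(1+\Delta\sigma_1G)
 +G_n(\Delta_n-\Delta)\sigma_1G
\]
shows that $G_n\to G$ strongly. This gives (b).
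\end{proof}

\begin{prop}[Hardy inequality]\label{prop:hardy}
Suppose the wall is repulsive. Let $\Lambda=L\Omega$ and $\varpi=(1+\delta)^{-2}$.
There is $C$ such that, for large $L$ and all $\phi\in L^2(\R^d;\mathfrak H)$,
\[
 \Q(\phi)+\la\phi,\varpi\phi\ra\le C\la\phi,(1-A_{T_c}^\Lambda)\phi\ra .
\]
\end{prop}

\begin{proof}
\emph{Roadmap.} We prove the inequality up to the mass in a layer of fixed width, and
then control that mass by \eqref{eq:rep}.

Write $\Q^\Lambda(\phi)=\la\phi,(1-A_{T_c}^\Lambda)\phi\ra$. The classical Hardy
inequality on $H_0^1(L\Omega)$ holds with a constant independent of $L$. Applied to
$\min\{\delta,1\}\widetilde\phi$, it gives
$\la\phi,\varpi\phi\ra\le C\Q(\phi)+C\|\1_{\{\delta<1\}}\phi\|^2$ by \eqref{eq:Q}. By
Lemma~\ref{lem:loc}(a), $\Q(\phi)\le\Q^\Lambda(\phi)+C\la\phi,e^{-\kappa\delta}\phi\ra$.
Since $e^{-\kappa\delta}/\varpi\to0$ as $\delta\to\infty$, we can fix $\rho\ge1$ with
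\begin{equation}\label{eq:H1}
 \Q(\phi)+\la\phi,\varpi\phi\ra\le C\Q^\Lambda(\phi)+C\|\1_{\{\delta<\rho\}}\phi\|^2 .
\end{equation}

Let $\eps>0$ and $\vartheta=\frac\pi2\min\{1,\eps\ln_+\frac{1+\delta}{1+\rho}\}$. Put
$\chi_0=\sin\vartheta$. The function $\cos\vartheta$ is supported in a set
$\{\delta\le\rho_\eps\}$. Multiply it by a quadratic partition of unity on the scale
$\rho_\eps/\eps$ to obtain $\chi_j$, $j\ge1$. Then $\sum_{j\ge0}\chi_j^2=1$, the
supports have bounded overlap, and $|\nabla\chi_j|^2\le C\eps^2\varpi$. By
\eqref{eq:IMS},
\[
 \Q^\Lambda(\phi)\ge\sum_j\Q^\Lambda(\chi_j\phi)-C\eps^2\la\phi,\varpi\phi\ra .
\]
The term $j=0$ is nonnegative by \eqref{eq:H1}.

By \eqref{eq:rep} and \eqref{eq:JJ},
$(\LL_{T_c}^\HH)^{-1}\ge J^*(1+c\1_{\{z_d<\rho+1\}})J$ on $L^2(\HH\times\HH)$. Hence
$1-A_{T_c}^\HH\ge c'\1_{\{z_d<\rho+1\}}$, where $c'=c/(1+c)$ is independent of
$\eps$. For $j\ge1$, either $A_{T_c}^\Lambda\chi_j=0$, or $\chi_j$ is supported
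within distance $C_\eps$ of a boundary point. Lemma~\ref{lem:flat}(a) therefore gives
\[
 \Q^\Lambda(\chi_j\phi)\ge c'\|\1_{\{\delta<\rho\}}\chi_j\phi\|^2-o(1)\|\chi_j\phi\|^2
\]
as $L\to\infty$ at fixed $\eps$, uniformly in $j\ge1$. Summing, we find
\[
 c'\|\1_{\{\delta<\rho\}}\phi\|^2\le\Q^\Lambda(\phi)+(C\eps^2+o(1))\la\phi,\varpi\phi\ra .
\]
Insert this in \eqref{eq:H1}, and choose first $\eps$ small and then $L$ large.
\end{proof}

\section{The nonlinear problem: interior bound and boundary behavior}\label{sec:nonlin}

We begin with the coercivity estimate. It does not require $\phi$ to be small.

\begin{lemma}[Nonlinear coercivity]\label{lem:coer}
There are $C,\rho_1>0$ such that, for all $\Lambda$ and all $0\le\phi\in L^2$ with
$\sup_i|\phi|_i\le m_0$,
\[
 \sum_{\delta(i)\ge\rho_1}|\phi|_i^4\le C\bigl(\Q(\phi)+\la\phi,N^\Lambda(\phi)\ra\bigr).
\]
For $\Lambda=\R^d$ the sum runs over all cubes.
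\end{lemma}

\begin{proof}
Keep only $\omega=\pi T$ in \eqref{eq:sign}. We have $\|Y\|\le C$ and
$\im R=\omega RR^*$. In terms of Schatten norms,
\[
 C\la\phi,N^\Lambda(\phi)\ra\ge\|X\|_4^4\ge\|\im X\|_4^4=\omega^4\|R^*\Delta R\|_4^4 .
\]
Choose $\varphi\in C_c^\infty(B(0,\rho_1))$ equal to $1$ on $Q_0+B(0,a)$, and let
$\varphi_i=\tau_i\varphi$. If $\delta(i)\ge\rho_1$, then $\varphi_i$ lies in the
domain of $h$. The vectors $(h-i\omega)\varphi_i$ have equal norms and split into
boundedly many orthogonal families. Hence
\[
 \sum_{\delta(i)\ge\rho_1}\la\varphi_i,\Delta\varphi_i\ra^4\le C\|R^*\Delta R\|_4^4 .
\]
Let $m_i\ge0$ be the mean of $\widetilde\phi$ on $Q_i$, and let $s_i=|\phi-m_ie|_i$.
Then $s_i\le C$. By \eqref{eq:Q} and Poincar\'e's inequality,
$\sum_is_i^2\le C\Q(\phi)$. Since $\phi\ge0$,
\[
 \la\varphi_i,\Delta\varphi_i\ra\ge\int_{Q_i}\la g,\phi(z)g\ra\dd z
 \ge\la f,\alpha_**f\ra\,m_i-Cs_i ,
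\]
and the coefficient of $m_i$ is positive. Thus
$|\phi|_i^4\le C\la\varphi_i,\Delta\varphi_i\ra^4+Cs_i^2$. Now sum over $i$.
\end{proof}

\begin{prop}[Interior bound]\label{prop:KO}
Let $\phi$ be a solution on $\Lambda\supset B(x,2r)$, where $r\ge1$ and
$|T-T_c|\le C_0r^{-2}$. There is a cutoff $\chi$, equal to $1$ on $B(x,r/2)$ and
supported in $B(x,r)$, such that
\[
 \Q(\chi\phi)+\sum_{|i-x|\le r}|\phi|_i^4\le Cr^{d-4}.
\]
The constant $C$ depends only on $\mu$, $f$ and $C_0$.
\end{prop}

\begin{proof}
\emph{Roadmap.} We apply Lemma~\ref{lem:coer} to $\chi\phi$ and absorb the nonlinear
localization error by Widman's hole-filling argument \cite{Wi}.

Set $\Phi(s)=\sum_{|i-x|\le s}|\phi|_i^4$. Let $r/2\le s<s'\le3r/2$ and $\ell=s'-s$.
Take $0\le\chi\le1$ equal to $1$ on $B(x,s+\ell/3)$, supported in $B(x,s'-\ell/3)$,
with $|\nabla\chi|\le C/\ell$. We claim that
\begin{equation}\label{eq:hole}
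 \Q(\chi\phi)+\Phi(s)\le C_1\bigl(\Phi(s')-\Phi(s)\bigr)+\tfrac12\Phi(s')+Cr^d\ell^{-4}.
\end{equation}
The left side is at most $Cr^d$, so we may assume that $\ell$ is large.
Lemma~\ref{lem:coer} on $\R^d$ bounds the left side by a constant times
$\Q(\chi\phi)+\la\chi\phi,N(\chi\phi)\ra$. By Lemma~\ref{lem:loc}(d), on each cube
meeting the support of $\chi$ the gap equation reads
\begin{equation}\label{eq:gapbulk}
 (1-A_T)\phi+N(\phi)=O(e^{-cr}).
\end{equation}
We test it with $\chi^2\phi$, and use \eqref{eq:IMS} and $\|A_T-A\|\le C\ell^{-2}$.
Cubes with $|i-x|>s'$ contribute at most $Cr^de^{-c\ell}$ by Lemma~\ref{lem:loc}(a).
The result is
\[
 \Q(\chi\phi)+\la\chi\phi,N(\chi\phi)\ra
 \le\la\chi\phi,N(\chi\phi)-\chi N(\phi)\ra
 +\frac C{\ell^2}\sum_{|i-x|\le s'}|\phi|_i^2+Cr^de^{-c\ell}.
\]
In the first term on the right, the cubes with $|i-x|\le s+\ell/6$ contribute at most
$Cr^de^{-c\ell}$, by Lemma~\ref{lem:loc}(d). By Lemma~\ref{lem:loc}(c), the other
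cubes meeting the support of $\chi$ contribute at most
\[
 C\sum|\phi|_i\{|\phi|^3\}_i\le C\bigl(\Phi(s')-\Phi(s)\bigr)+Cr^de^{-c\ell}.
\]
The second term is at most $C\ell^{-2}r^{d/2}\Phi(s')^{1/2}$. Young's inequality
gives \eqref{eq:hole}.

With $\nu=(C_1+\frac12)/(C_1+1)<1$, we obtain
$\Phi(s)\le\nu\Phi(s')+Cr^d(s'-s)^{-4}$. Choose $\tau<1$ with $\tau^4>\nu$, and
iterate along $s_n=\frac32r-\frac12r\tau^n$. This gives $\Phi(r)\le Cr^{d-4}$.
Finally, apply \eqref{eq:hole} with $s=r/2$ and $s'=r$.
\end{proof}

\begin{prop}[The GL equation in the interior]\label{prop:int}
Let $\mathcal O\subset\R^d$ be open and connected, $r=r_n\to\infty$ and
$r^2(1-T_n/T_c)\to D$. Let $\phi_n$ be solutions on $\Lambda_n$ at $T_n$. Suppose
that each compact subset of $\mathcal O$ lies in $\Lambda_n/r$ for large $n$.

Then, along a subsequence, $r\phi_n\to\psi$ at scale $r$ locally in $\mathcal O$,
where $\psi\in C^2(\mathcal O)$ solves \eqref{eq:GL}. Either $\psi>0$ or
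$\psi\equiv0$. In the second case, for $S\Subset\mathcal O$ and uniformly over fields
$W,W'$ supported in $rS$,
\begin{equation}\label{eq:small}
 r^2\bigl|\la W,(M_{\phi_n}-A_{T_n})W'\ra_r\bigr|\le o(1)\,\Q_r(W)^{1/2}\Q_r(W')^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Proposition~\ref{prop:KO}, Lemma~\ref{lem:scale}(a) and a diagonal argument give a
local limit $\psi\in H^1_{\rm loc}(\mathcal O)$. It is nonnegative because
$\la e,\phi_n(z)\ra\ge0$.

Let $\zeta\in C_c^\infty(\mathcal O)$, and apply $r^3\la\zeta_r,\cdot\ra_r$ to
\eqref{eq:gapbulk}. By Lemma~\ref{lem:loc}(d), we may cut off $\phi_n$ outside $r$
times a compact neighborhood of $\operatorname{supp}\zeta$. By
Lemma~\ref{lem:loc}(c), replacing $N$ by $\mathcal C$ costs at most
\[
 Cr^{3-d}\sum_i|\phi_n|_i^5\le Cr^{3-d}\sum_i|\phi_n|_i^4\le C/r .
\]
Lemma~\ref{lem:scale}(b) and (c) now give the weak form of \eqref{eq:GL}. Elliptic
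regularity and the strong maximum principle give the stated properties of $\psi$.

For $S\Subset S'\Subset\mathcal O$, Lemma~\ref{lem:loc}(a) and (b) and H\"older's
inequality bound the left side of \eqref{eq:small} by
\[
 C\bigl(\|\1_{rS'}\,r\phi_n\|_{4,r}^2+o(1)\bigr)\|W\|_{4,r}\|W'\|_{4,r}.
\]
If $\psi\equiv0$, Lemma~\ref{lem:scale}(a) completes the proof.
\end{proof}

\subsection{Growth at an attractive wall}
Let $\phi_L$ be the nonnegative minimizer of $\RR$ on $L\Omega$ at
$T=T_c(1-DL^{-2})$. By Proposition~\ref{prop:int} with $r=L$ and $\mathcal O=\Omega$,
the fields $L\phi_L$ have subsequential limits $\psi$.

\begin{prop}[Divergence at the boundary]\label{prop:growth}
If the wall is attractive, every such limit satisfies
$\psi\ge c/\dist(\cdot,\partial\Omega)$ near $\partial\Omega$, for some $c>0$.
\end{prop}

\begin{proof}
\emph{Roadmap.} We measure by how much the operator inequality
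$\phi_L\ge(\theta/r)e$ fails at distance $r$ from the wall. We show that the failure
is small at a fixed large $r$, and that it stays small when $r$ is doubled.

For $0\le\Psi\in\mathfrak H$, let
\[
 \mathsf d(\Psi)=\|(e-\Psi)_+\|=\min\{\|e-Z\|:Z=Z^*\le\Psi\}.
\]
This function is nonincreasing and $1$-Lipschitz, and
$(1-\la e,\Psi\ra)_+\le\mathsf d(\Psi)\le1$. If $\Psi$ is injective on $L^2(\Sigma)$,
then $\mathsf d(s\Psi)\to0$ as $s\to\infty$. Indeed, the operators $\Psi B\Psi$ with
$B$ bounded and self-adjoint are dense among the self-adjoint elements of
$\mathfrak H$, and each lies below a multiple of $\Psi$.

For $x\in\partial(L\Omega)$, let $U(x,r)=\{z:|z-x|<3r,\ r<\delta(z)<2r\}$. Its flat
model is $U_0=\{y:|y|<3,\ 1<y_d<2\}$. Define
\[
 E_L(r,\theta)=\sup_{x\in\partial(L\Omega)}r^{-d}\int_{U(x,r)}
 \mathsf d\Bigl(\frac r\theta\phi_L(z)\Bigr)^2\dd z .
\]

\emph{Step 1: a fixed distance.}
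We claim that for $r>a$ and $\eta>0$, we have $E_L(r,\theta)\le\eta$ whenever
$\theta$ is small enough and $L$ is large enough.

Otherwise there are $\theta_n\to0$ and a boundary sequence along which the bound
fails at $x=0$. By Lemma~\ref{lem:flat}(b), the minimizers $\phi_n$ converge locally
along a subsequence to a solution $\phi$ on $\HH$. By Proposition~\ref{prop:min},
$M_\phi\le1$. If $\phi=0$, this says $A_{T_c}^\HH\le1$, that is, $K_{T_c}^\HH\ge V$.
Since the wall is attractive, $\phi\ne0$. By Lemma~\ref{lem:pos}(c), $\phi(z)$ is
then injective for $z_d>a$. For each $s>0$,
\[
 \limsup_n\int_{U(0,r)}\mathsf d\Bigl(\frac r{\theta_n}\phi_n\Bigr)^2
 \le\int_{rU_0}\mathsf d(s\phi)^2 .
\]
The right side tends to zero as $s\to\infty$, a contradiction.

\emph{Step 2: a comparison problem.}
Let $S=(-k,k)^{d-1}\times(\frac12,k)$, $S_1=S\cap\{1<y_d<2\}$ and $q=9b_1\1_{S_1}$.
For $v\in L^2(S_1)$, let $w[v]\in H_0^1(S)$ solve
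\begin{equation}\label{eq:w}
 -b_1\nabla^2w+qw=qv .
\end{equation}
By the maximum principle, $0\le w[1]\le1$, and $w[1]$ increases with the domain. As
$k\to\infty$ it therefore converges locally uniformly to a bounded solution that
depends only on $y_d$. This limit is constant for $y_d\ge2$. Solving the ordinary
differential equation on $(1,2)$ shows that the constant is at least
$1-1/\cosh3>0.9$.

Fix $k>6$ so that $w[1]\ge3/4$ on $2U_0$. As $d\le3$, the map $v\mapsto w[v]$ is
bounded from $L^2$ to $L^\infty$. Cover $S_1$ by $n_0$ translates of $U_0$ parallel
to $\partial\HH$. Then fix $0<\eta<|U_0|/8$ so small that
\begin{equation}\label{eq:half}
 \|v-1\|_{L^2(S_1)}^2\le n_0\eta\quad\Longrightarrow\quad w[v]\ge\tfrac12
 \ \text{ on }2U_0 .
\end{equation}

\emph{Step 3: doubling the distance.}
We claim that there is $\eps_0>0$ such that, for $\theta\le\eps_0$ and
$\eps_0^{-1}\le r\le\eps_0L$,
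\begin{equation}\label{eq:double}
 E_L(r,\theta)\le\eta\quad\Longrightarrow\quad E_L(2r,\theta)\le\eta .
\end{equation}
Otherwise there is a boundary sequence, with $\theta_n\to0$, $r=r_n\to\infty$ and
$r/L_n\to0$, for which the hypothesis holds and the conclusion fails at $x=0$. Put
$\Psi_n=r\phi_n/\theta_n$. The sets $U(0,2r)/r$ converge in measure to $2U_0$. To
reach a contradiction, it thus suffices to find self-adjoint fields $Z_n$ on $2rU_0$
with
\begin{equation}\label{eq:goal}
 Z_n\le2\Psi_n,\qquad Z_n(r\,\cdot)\to e\ \text{ in }L^2(2U_0).
\end{equation}
Apply Proposition~\ref{prop:int} with $\mathcal O=\HH$, noting that
$r^2(T_n-T_c)\to0$. Call the limit $\psi_0$. If $\psi_0>0$, then
$Z_n=r\phi_n/\psi_0(\cdot/r)$ satisfies \eqref{eq:goal} for large $n$.

Suppose that $\psi_0\equiv0$. On self-adjoint fields supported in $rS$, consider
\[
 \mathcal H_n=r^2\1_{rS}(1-M_{\phi_n})\1_{rS}+q(\cdot/r).
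\]
By \eqref{eq:small} and Lemma~\ref{lem:scale}(a), for large $n$,
\begin{equation}\label{eq:Hn}
 \la W,\mathcal H_nW\ra_r\ge\tfrac12\Q_r(W)\ge c\|W\|_{2,r}^2 .
\end{equation}
Let $\Theta_n=e-(e-\Psi_n)_+\le\Psi_n$. The hypothesis of \eqref{eq:double} gives
\[
 \limsup_n\|\Theta_n(r\,\cdot)-e\|_{L^2(S_1)}^2\le n_0\eta .
\]
Along a subsequence, $\la e,\Theta_n(r\,\cdot)\ra\rightharpoonup v$ in $L^2(S_1)$,
and $v$ satisfies the hypothesis of \eqref{eq:half}. Define $W_n$ by
$\mathcal H_nW_n=q(\cdot/r)\Theta_n$. By \eqref{eq:Hn}, $\Q_r(W_n)$ is bounded, so a
subsequence converges at scale $r$ to some $w\in H_0^1(S)$. Test the equation for
$W_n$ with $\zeta_r$, where $\zeta\in C_c^\infty(S)$. Then \eqref{eq:small} and
Lemma~\ref{lem:scale}(b) give $w=w[v]$. In particular, $w\ge1/2$ on $2U_0$.

We now show that $W_n\le\Psi_n$. Since $M_{\phi_n}\Psi_n=\Psi_n\ge0$ and $M_{\phi_n}$
preserves positivity,
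\[
 \mathcal H_n(\1_{rS}\Psi_n)\ge q(\cdot/r)\Psi_n\ge q(\cdot/r)\Theta_n=\mathcal H_nW_n .
\]
Write $\1_{rS}\Psi_n-W_n=\Xi_+-\Xi_-$, where $\Xi_\pm\ge0$ and $\Xi_+\Xi_-=0$ at each
point. Pairing the last inequality with $\Xi_-$ gives
\[
 \la\Xi_-,\mathcal H_n\Xi_-\ra\le\la\Xi_-,\mathcal H_n\Xi_+\ra
 =-r^2\la\Xi_-,M_{\phi_n}\Xi_+\ra\le0 .
\]
By \eqref{eq:Hn}, $\Xi_-=0$. Hence $Z_n=W_n/w(\cdot/r)$ satisfies \eqref{eq:goal},
and \eqref{eq:double} is proved.

\emph{Step 4: the macroscopic scale.}
Fix $r_0>\max\{a,\eps_0^{-1}\}$, and choose $\theta\le\eps_0$ by Step~1 with $r=r_0$.
By induction, $E_L(2^jr_0,\theta)\le\eta$ for large $L$ and all $j\ge0$ with
$2^jr_0\le\eps_0L$.

Let $y\in\Omega$ have small distance $s$ from $\partial\Omega$, and let $x$ be the
nearest boundary point. Choose $j=j(L)$ with $2^jr_0/L\in[s/2,s]$, and pass to a
subsequence along which this ratio tends to some $\rho$. With $U(x,\rho)$ now defined
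relative to $\Omega$, we obtain
\[
 \rho^{-d}\int_{U(x,\rho)}(1-\rho\psi/\theta)_+^2\le\eta .
\]
For small $s$ we have $|U(x,\rho)|\ge\rho^d|U_0|/2$. As $\eta<|U_0|/8$, it follows
that $\psi\ge\theta/(2\rho)$ at some point of $U(x,\rho)$. By Lemma~\ref{lem:large},
$\psi\le C/\dist(\cdot,\partial\Omega)$. At distance at least $\rho/2$ from the
boundary, \eqref{eq:GL} is thus a linear equation with potential $O(\rho^{-2})$.
Harnack's inequality gives $\psi(y)\ge c\theta/s$, with $c$ independent of $y$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:dual}, Lemma~\ref{lem:pos}(a) and Proposition~\ref{prop:min} give the
statements on existence, uniqueness and positivity, with
$\alpha_L=\alpha[J^*\phi_L]$. Consider a subsequence along which $L\phi_L\to\psi$ as
in Proposition~\ref{prop:int}.

\emph{The pair wave function.}
Let $K'\subset\Omega$ be a compact neighborhood of $K$. By Lemma~\ref{lem:loc}(c) and
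(d) and Proposition~\ref{prop:KO},
\[
 L^{2-d}\bigl\|\1_{LK}\bigl(\alpha_L-\LL_T^{\R^d}J^*(\1_{LK'}\phi_L)\bigr)\bigr\|_2^2
 \le CL^{-2}.
\]
Since $\LL_T^{\R^d}J^*$ is bounded and continuous in $T$, we may replace $T$ by $T_c$
and $L\phi_L$ by $\psi(\cdot/L)e$, with an error $o(1)$. In the decomposition of
Lemma~\ref{lem:bulk}, this operator has the fibers $\pi_k(-i\nabla)J_k^*$. As
$k\to0$, they send $e$ to $(2K_{T_c})^{-1}2V\alpha_*+o(1)=\alpha_*+o(1)$. Dominated
convergence in $k$ gives \eqref{eq:conv} along the subsequence. It remains to
identify $\psi$; convergence of the whole family then follows.

\emph{Attractive wall.}
Proposition~\ref{prop:growth} and Lemma~\ref{lem:large} give (i).

\emph{Repulsive wall.}
Testing the gap equation with $\phi_L$ gives
\[
 \la\phi_L,(1-A_{T_c}^\Lambda)\phi_L\ra+\la\phi_L,N^\Lambda(\phi_L)\ra
 \le CL^{-2}\|\phi_L\|^2 .
\]
We apply Proposition~\ref{prop:hardy} and Lemma~\ref{lem:coer}. The cubes with
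$\delta(i)<\rho_1$ are controlled by $\la\phi_L,\varpi\phi_L\ra$, since
$|\phi_L|_i\le m_0$. As $\phi_L$ is supported within distance $a$ of $L\Omega$,
\[
 \Q(\phi_L)+\sum_i|\phi_L|_i^4\le CL^{-2}\|\phi_L\|^2
 \le CL^{d/2-2}\Bigl(\sum_i|\phi_L|_i^4\Bigr)^{1/2}.
\]
So the left side is $O(L^{d-4})$. By Lemma~\ref{lem:scale}(a), $L\phi_L\to\psi$ at
scale $L$ on all of $\R^d$, and $\psi\in H_0^1(\Omega)$.

If $\psi\equiv0$, then $M_{\phi_L}\le1$, \eqref{eq:small} and
Lemma~\ref{lem:scale}(b) give $\int(b_1|\nabla\zeta|^2-b_2D\zeta^2)\ge0$ for all real
$\zeta\in C_c^\infty(\Omega)$. In this case $0$ is the unique minimizer of
$\mathcal E$. If $\psi>0$, then \eqref{eq:GL} gives
$\mathcal E(\psi)=-\frac14b_3\int\psi^4<0$. A nonnegative minimizer of $\mathcal E$
is then also a positive solution in $H_0^1(\Omega)$. There is at most one such
solution \cite{BO}, so it equals $\psi$.

\emph{The free energy.}
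In the repulsive case, $\|Y\|\le C\sup_i|\phi_L|_i^2\to0$ uniformly in $\omega$.
Comparing \eqref{eq:energy} with \eqref{eq:sign}, we get
\[
 \FF(\Gamma_L)-\FF(\Gamma_0)=\tfrac12\RR(\phi_L)
 =-\tfrac14(1+o(1))\la\phi_L,N^\Lambda(\phi_L)\ra .
\]
Since $L\phi_L$ converges in $\|\cdot\|_{4,L}$, the cubes with $\delta(i)\le\sqrt L$
contribute $o(L^{d-4})$, both for $N^\Lambda$ and for $N$. By
Lemma~\ref{lem:loc}(d), we may thus replace $N^\Lambda$ by $N$. Lemmas
\ref{lem:loc}(c) and \ref{lem:scale}(c) then give
$L^{4-d}\la\phi_L,N(\phi_L)\ra\to b_3\int\psi^4=-4\mathcal E(\psi)$. This completes
the proof of (ii).
\end{proof}

\section*{AI declaration}
This manuscript, including its proofs, was produced by an AI system. It has not been
refereed.

\appendix
\section{Solutions that diverge at the boundary}\label{app:large}

The following facts go back to \cite{Ke,Os,LN,BM}. We include the standard barrier
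argument because the nonlinearity is not monotone for $D>0$. In this appendix,
$\delta=\dist(\cdot,\partial\Omega)$.

\begin{lemma}\label{lem:large}
Every nonnegative solution $\psi\in C^2(\Omega)$ of \eqref{eq:GL} satisfies
$\psi\le C/\delta$. At most one of them tends to $+\infty$ at $\partial\Omega$, and
for it $\delta\psi\to c_*:=\sqrt{2b_1/b_3}$.
\end{lemma}

\begin{proof}
The function $b_3v^3-b_2Dv$ is increasing for $v\ge v_0$, say. Fix $0<\eps<c_*$. Let
$\delta_0$ be small, $0<s<\delta_0/2$, and $v_\pm=(c_*\pm\eps)/(\delta\mp s)$. Near
the boundary $|\nabla\delta|=1$ and $\nabla^2\delta$ is bounded. Hence $v_+\ge v_0$
is a strict supersolution on $\{s<\delta<\delta_0\}$, and $v_-$ is a strict
subsolution on $\{\delta<\delta_0\}$.

It follows that $\psi-v_+$ has no positive local maximum. It tends to $-\infty$ as
$\delta\downarrow s$, so it is bounded above uniformly in $s$. Thus
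$\psi\le(c_*+\eps)/\delta+C_\eps$. If $\psi\to\infty$ at the boundary, we may assume
$\psi\ge v_0$ on $\{\delta<\delta_0\}$. The same argument for $v_--\psi$ then gives
$\psi\ge(c_*-\eps)/\delta-C_\eps$.

Two such solutions are positive, and $\psi_1/\psi_2\to1$ at the boundary. At an
interior maximum of this quotient,
\[
 0\ge b_1\Bigl(\frac{\nabla^2\psi_1}{\psi_1}-\frac{\nabla^2\psi_2}{\psi_2}\Bigr)
 =b_3(\psi_1^2-\psi_2^2).
\]
Hence $\psi_1\le\psi_2$, and by symmetry $\psi_1=\psi_2$.
\end{proof}

\section{Repulsive walls at low density}\label{app:rep}

\begin{prop}
Let $2V=f*f$ with $f$ as in Assumption~\ref{as:V}, and suppose that
$E_0=\inf\sigma(-\nabla^2-V)<0$. If $\mu-E_0>0$ is sufficiently small, then $T_c>0$
and the wall is repulsive.
\end{prop}

\begin{proof}
Write $K_T=\xi+k_T$ with $k_T=2\xi/(e^{\xi/T}-1)>0$. For $E_0<\mu<0$ we have $T_c>0$,
and $T_c\to0$ as $\mu\downarrow E_0$. In this limit $k_{T_c}\to0$ in the Schwartz
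topology. So the spectral gap of $K_{T_c}-V$ stays above some $c_0>0$, and its
$L^2$-normalized ground state $\alpha_0$ converges. All constants below are uniform.

By the method of images, the kernel of $k_{T_c}$ on $\HH$ differs from the one on
$\R^d$ by a reflected kernel. By Schur's test, this difference is bounded as a form
by $o(1)(1+x_d)^{-2}$. We also use the inequality \cite[Lemma 2.7]{RS}
\[
 \frac{s+t}{\tanh s+\tanh t}\ge\frac12\Bigl(\frac s{\tanh s}+\frac t{\tanh t}\Bigr).
\]
Extend $\alpha\in H_0^1(\HH\times\HH)$ by zero. Let $P_x$ and $P_y$ be the
projections onto the kernels of the form $v(y)\alpha_0(x-y)$ and $v(x)\alpha_0(x-y)$,
respectively. Then
\[
 \la\alpha,(K_{T_c}^\HH-V)\alpha\ra\ge\tfrac12c_0I_1-o(1)I_2,
\]
where
\[
 I_1=\la\alpha,(2-P_x-P_y)\alpha\ra,\qquad
 I_2=\iint_{\HH\times\HH}\bigl((1+x_d)^{-2}+(1+y_d)^{-2}\bigr)|\alpha|^2 .
\]
Write $P_y\alpha=v(x)\alpha_0(x-y)$. The function $v$ vanishes outside $\HH$, and
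\[
 c\int\min\{k^2,1\}|\widehat v|^2\le\|v\|^2-\|\alpha_0^2*v\|^2
 =\|(1-P_x)P_y\alpha\|^2\le2I_1 .
\]
Hardy's inequality on $\{x_d>-1\}$, applied to $\beta*v$, gives
$\int_\HH(1+x_d)^{-2}|v|^2\le CI_1$. Since $\|\alpha-P_y\alpha\|^2\le I_1$, this
bounds the first half of $I_2$. The second half is treated in the same way. Hence
$I_2\le CI_1$, which implies \eqref{eq:rep}.
\end{proof}

\end{document}
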